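\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Sim}{\mathbb S}
\newcommand{\Alt}{\mathbb A}
\newcommand{\toba}{\mathfrak B}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Sc}{\mathcal S}
\newcommand{\trid}{\triangleright}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\Sp}{\mathbf{Sp}}
\newcommand{\SO}{\mathbf{SO}}
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Hur}{\operatorname{Hur}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lema}{Lemma}[section]
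\newtheorem{theorem}[lema]{Theorem}
\newtheorem{cor}[lema]{Corollary}
\newtheorem{prop}[lema]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[lema]{Remark}

\def\pf{\begin{proof}}
\def\epf{\end{proof}}

\begin{document}

\title[Generic isotropy groups of prehomogeneous vector spaces]
{Generic isotropy groups of prehomogeneous\\ vector spaces and racks of type C}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let a connected reductive complex group act linearly with a dense orbit, and let $A$ be
the component group of a generic isotropy group. We prove that $A$, modulo its
hypercenter, is a direct product of copies of $\Sim_3$, $\Sim_4$ and $\Sim_5$.
For irreducible representations this follows from the classification of Sato and Kimura;
the reducible ones have not been classified. We attach a rack to the action, show that its
Nichols algebra is finite-dimensional, and apply the criterion of type C together with the
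theorems of Heckenberger and Vendramin on which it rests.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
A \emph{reductive prehomogeneous vector space} is a finite-dimensional representation $U$
of a connected reductive complex algebraic group $\Gamma$ with an open orbit $O$.
Fix $u_0\in O$, let $H$ be its isotropy group and set
\[
A=H/H^\circ .
\]
The finite group $A$ governs the arithmetic of the space: over a number field, the rational
orbits in $O$ give classes in the Galois cohomology of $A$. For binary cubic forms, pairs of
ternary quadratic forms and quadruples of quinary alternating forms, with $\Gamma$ acting
faithfully, $H$ is $\Sim_3$, $\Sim_4$ and $\Sim_5$ respectively. This is why these spaces
parametrize extensions of degree $3$, $4$ and $5$ \cite{WY}, and it is the starting
point of the parametrization of quartic and quintic rings \cite{B1,B2}.

Which other Galois groups can be reached in this way? For irreducible $U$ the answer can be
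read from the tables of Sato and Kimura \cite{SK}. For reducible $U$ there are lists under
restrictive hypotheses, for instance when $\Gamma$ has one or two simple factors
\cite{K1,KKIY}, but there is no general classification, and to our knowledge the question
has remained open. Replacing $\Gamma$ by a finite cover changes $A$ by a central extension,
so it is natural to ask for the quotient $\overline A$ of $A$ by its hypercenter.
We determine all the possibilities.

\begin{theorem}\label{thm:main}
For every reductive prehomogeneous vector space, $\overline A$ is a direct product of
copies of $\Sim_3$, $\Sim_4$ and $\Sim_5$, and every such product occurs.
More precisely, $A$ is the product of pairwise commuting normal subgroups $A_J$,
each of them as in Table \ref{tab:blocks}.
\end{theorem}

\begin{table}[ht]
\caption{The factors $A_J$ and the conjugacy classes of meridians that generate them.}
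\label{tab:blocks}
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
number of classes & sizes & $A_J$ \\
\hline\hline
$1$ & & cyclic, or $\overline{A_J}\simeq\Sim_3$, $\Sim_4$, $\Sim_5$ \\
\hline
$2$ & $2$ and $3$ & $\overline{A_J}\simeq \Sim_3$ \\
\hline
$\geq 2$ & all $2$ & $A_J/Z(A_J)$ elementary abelian $2$-group \\
\hline
\end{tabular}
\end{center}
\end{table}

\pf
The decomposition is Proposition \ref{prop:structure}. It shows that $A$ is a quotient of
$\prod_J A_J$ by a central subgroup, whence $\overline A\simeq\prod_J\overline{A_J}$.
Direct sums of the three spaces above realize all the products.
\epf

\begin{cor}\label{cor:quotients}
Every quotient of $A$ with trivial center is a direct product of copies of $\Sim_3$, $\Sim_4$
and $\Sim_5$. In particular, $A$ does not map onto $\Alt_n$ for $n\geq4$, onto $\Sim_n$ for
$n\geq 6$, or onto a transitive subgroup of $\Sim_5$ of order $10$ or $20$.
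If $|A|$ is odd, then $A$ is abelian.
\end{cor}

\pf
A centerless quotient $Q$ of $A$ is a quotient of $\overline A$. The images in $Q$ of the
factors of $\overline A$ commute with each other, so they are centerless and $Q$ is their
direct product. For the last claim, the non-cyclic groups in Table \ref{tab:blocks} have even order.
\epf

\subsection{}
Let $\{f_i=0\}$, $i\in I$, be the irreducible hypersurfaces contained in $U-O$ and let
$f=\prod_i f_i$. The small loops around $\{f_i=0\}$ define a conjugacy class $X_i$ of $A$.
We call $X=\coprod_i X_i$ the \emph{rack of meridians}, and we write $\toba(X)$ for its
Nichols algebra with the constant cocycle $-1$.
The next result is the link between the two subjects.

\begin{theorem}\label{thm:nichols}
For every reductive prehomogeneous vector space, the Nichols algebra $\toba(X)$ is
finite-dimensional. Hence $X$ is not of type C. If $A$ has trivial center, then the top degree
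of $\toba(X)$ is at most $\deg f$.
\end{theorem}

\pf
Combine Proposition \ref{prop:vanishing} with Lemma \ref{lem:trivial-degree} and
Proposition \ref{prop:blocks}.
\epf

The proof of this theorem uses no classification of prehomogeneous vector spaces.
For the three spaces above, $f$ is the discriminant, of degree $4$, $12$ or $40$, and $X$ is the
class of transpositions. We thus obtain, in one stroke and without a computer, that the Nichols
algebras of the transpositions in $\Sim_3$, $\Sim_4$, $\Sim_5$ are finite-dimensional, with top
degrees at most $4$, $12$, $40$. These algebras are known, the last one by a computer
calculation of Gra\~na, and the three bounds are attained; see \cite{V,A+}.

\subsection{}
The criterion of type C is due to Andruskiewitsch, Carnovale and Garc\'ia \cite{ACG}.
It turns the classification \cite{HV1} into a bound on the sizes of two conjugacy classes that do
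not commute. In \cite{ACG} one starts from a group and concludes that Nichols algebras are
infinite-dimensional. We use the same idea in the opposite direction: geometry provides a
finite-dimensional Nichols algebra, and the bound restricts the group.

The connection between Nichols algebras and Hurwitz spaces goes back to Ellenberg, Tran and
Westerland \cite{ETW} and to Kapranov and Schechtman \cite{KS}. The reading of the quantum
symmetrizer as an intersection pairing comes from \cite{SV,KS}; we prove the version that we need.
The closest earlier work is that of Chang \cite{C}, who used spaces of quasimaps to relate the
Nichols algebras of transpositions in degree at most $5$ to the Igusa zeta functions of the
three spaces above. Our spaces of sections are of the same kind. The duality argument in
Lemma \ref{lem:acyclic} is modeled on the functional equation of Sato, see \cite{K2}.

Theorem \ref{thm:main} relies on \cite{SK} for the first row of Table \ref{tab:blocks}, so it
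is not a new proof of the irreducible case. A filtration of $U$ reduces each layer of $A$ to that
case, but it says little about the way in which the layers act on each other. This is
what the Nichols algebra controls, and it is how groups such as $\Alt_4$ are excluded.
We do not determine which nilpotent groups occur, and we do not treat non-reductive $\Gamma$.

\subsection*{Notation}
We work over $\C$. The center of a group $G$ is $Z(G)$, and $\overline G$ is the quotient of $G$
by its hypercenter, the union of the upper central series. We use this only when $G/Z(G)$ is finite.
The group $\overline G$ does not change under central extensions, and a surjection
$G\to G'$ induces a surjection $\overline G\to\overline{G'}$. We set
$\Sc=\{1,\Sim_3,\Sim_4,\Sim_5\}$. A centerless quotient of a member of $\Sc$ belongs to $\Sc$.

If $E$ is a principal $\Gamma$-bundle and $W$ is a $\Gamma$-module, then $W_E$ is the
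associated vector bundle. The coordinate on $\Pb^1$ is $z$, and $w=1/z$.
Homology and cohomology of topological spaces have rational coefficients.

\section{Preliminaries on racks}\label{sec:racks}

In this section $A$ is any finite group and $(X_i)_{i\in I}$ is a finite family of conjugacy
classes that generate $A$. Repetitions and the trivial class are allowed.

\subsection{Racks and Nichols algebras}
The disjoint union $X=\coprod_i X_i$ is a rack: if $x\in X$ and $y\in X_j$, then
$x\trid y=xyx^{-1}\in X_j$. The space $V=\C X$ has the braiding
\[
c(x\otimes y)=-(x\trid y)\otimes x,
\]
and $\toba(X)$ is its Nichols algebra; see \cite{HS} for generalities.
The braid group acts on $X^n$ by the Hurwitz moves $(x,y)\mapsto(x\trid y,x)$ on adjacent entries.
Let $T_\pi$ be the permutation of $X^n$ given by the positive lift of $\pi\in\Sim_n$. Then
\[
\toba^n(X)=V^{\otimes n}/\ker \mathfrak S_n,\qquad
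\mathfrak S_n=\sum_{\pi\in\Sim_n}\sgn(\pi)\,T_\pi .
\]
The Hurwitz moves preserve the product of a tuple, so $\toba(X)$ is graded by $A$.
We write $X^n_1$ for the set of tuples with product $1$, and $\toba^n(X)_1$ for the
corresponding component.

\begin{lema}\label{lem:trivial-degree}
Assume that $\toba^n(X)_1=0$ for all $n>N$. Then $\dim\toba(X)<\infty$.
If moreover $Z(A)=1$, then $\toba^n(X)=0$ for all $n>N$.
\end{lema}

\pf
Consider a monomial of length at least $|A|(N+1)$. Among its initial products, the empty one
included, some element of $A$ appears $N+2$ times. So the monomial has a subword of length
greater than $N$ with product $1$, and it vanishes. The top component of a finite-dimensional
Nichols algebra is a line. It is stable under conjugation by $A$, so its degree lies in $Z(A)$.
\epf

\subsection{Racks of type C}
Recall from \cite[Definition 2.3]{ACG} that a rack is \emph{of type C} if it has a subrack
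$Y=R\coprod S$, where $R$ and $S$ are orbits of the inner group of $Y$, such that
$r\trid s\neq s$ for some $r\in R$, $s\in S$, and
\[
\min\{|R|,|S|\}>2\qquad\text{or}\qquad\max\{|R|,|S|\}>4 .
\]
By the proof of \cite[Theorem 2.9]{ACG}, a Yetter-Drinfeld module over a finite group whose
support contains such a rack has an infinite-dimensional Nichols algebra. We also need to know
what happens for the few sizes that this criterion leaves, and for more than two orbits.

\begin{theorem}\label{thm:HV} \cite[Theorem 2.1]{HV1}, \cite{HV2}
Let $G$ be a finite non-abelian group and let $V_1,\dots,V_\theta$, $\theta\geq2$, be simple
Yetter-Drinfeld modules over $\C G$ of dimension at least $2$ whose supports generate $G$.
Join $i\neq j$ when $c^2\neq\id$ on $V_i\otimes V_j$, and assume that the resulting graph is
connected. Assume also that $\dim\toba(V_1\oplus\dots\oplus V_\theta)<\infty$.
\begin{enumerate}[leftmargin=*,label=\rm{(\alph*)}]
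\item If $\theta=2$ then, up to the order, one of the following holds:
\begin{enumerate}[label=\rm{(\roman*)}]
\item $\dim V_1=\dim V_2=2$;
\item $\dim V_1=2$, $\dim V_2=3$ and $G/Z(G)\simeq\Sim_3$;
\item\label{item:gamma4} $\dim V_1=2$, $\dim V_2=4$, and there are $h$ in the support of $V_1$ and
$\epsilon\in[G,G]$, commuting with $h$, such that $\epsilon$ acts on $(V_1)_h$ by a primitive
fourth root of $1$.
\end{enumerate}
\item If $\theta\geq3$, then $\dim V_i=2$ for all $i$. \qed
\end{enumerate}
\end{theorem}

The three cases of (a) are the examples over the groups $\Gamma_2$, $\Gamma_3$ and $\Gamma_4$ of
\cite{HV1}. Part (b) is the consequence of the classification in \cite{HV2} that is
also used in \cite{A+}.

Join $i\neq j\in I$ when some element of $X_i$ does not commute with some element of $X_j$.
The connected components $J\subseteq I$ of this graph are the \emph{blocks}. Let $A_J$ be the
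subgroup generated by the $X_j$, $j\in J$. The $A_J$ are normal, commute with each other and
generate $A$. Therefore $X_j$ is a single conjugacy class of $A_J$ for every $j\in J$.

\begin{prop}\label{prop:blocks}
Assume that $\dim\toba(X)<\infty$. Then $X$ is not of type C, and every block $J$ with
$|J|\geq2$ is as in the second or the third row of Table \ref{tab:blocks}.
\end{prop}

\pf
Let $(e_i)$ be the standard basis of $(\Z/2)^I$. We make $V$ a Yetter-Drinfeld module over
$A\times(\Z/2)^I$ as follows: $x\in X_i$ has degree $(x,e_i)$, the group $A$ acts by conjugation,
and each $e_i$ acts by $-1$. The braiding is $c$ and the support is isomorphic to $X$.
So $X$ is not of type C.

Let $|J|\geq2$ and let $G$ be generated by the elements $(x,e_j)$, $x\in X_j$, $j\in J$.
It is a central extension of $A_J$. The $V_j=\C X_j$, $j\in J$, are simple Yetter-Drinfeld
modules over $G$. They have dimension at least $2$, since no $X_j$ is central.
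Also, $c^2=\id$ on $V_i\otimes V_j$ exactly when $X_i$ and $X_j$ commute elementwise.
Thus Theorem \ref{thm:HV} applies.

An element of $[G,G]$ lies in $A\times\{0\}$, so it fixes each basis vector whose degree it
centralizes. This excludes case \ref{item:gamma4}. In case (ii) we get
$\overline{A_J}\simeq\overline G\simeq\Sim_3$. In the remaining cases $|X_j|=2$ for all
$j\in J$. The group $A_J$ acts on $\coprod_{j\in J}X_j$ with kernel $Z(A_J)$, and hence
$A_J/Z(A_J)$ embeds in $(\Z/2)^J$.
\epf

\subsection{Hurwitz spaces and the quantum symmetrizer}\label{subsec:hurwitz}
Let $\Sym_n\simeq\C^n$ be the space of effective divisors of degree $n$ on $\C$, and let
$\Conf_n$ be the open set of reduced divisors. We shall use the function
\[
p\colon\Sym_n\to\C,\qquad p(z_1+\dots+z_n)=z_1^2+\dots+z_n^2,
\]
and we write $p$ also for its pullback to any space over $\Sym_n$.

Let $\Hur_n\to\Conf_n$ be the following finite covering. A point over $D$ consists of a labeling
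$D\to I$ and a homomorphism $\pi_1(\Pb^1-D,\infty)\to A$ that sends the small loops around a
point with label $i$ into $X_i$. If the points of $D$ have distinct real parts, then we order them
by real part and join them to $\infty$ by vertical half-lines. This identifies the fiber over $D$
with $X^n_1$, and the monodromy of the covering is the Hurwitz action.

Let $M=1^2+\dots+n^2$ and fix $\rho>0$ with $\rho^2>2M$. Consider the subsets
\begin{align*}
\alpha&=\Big\{\sum_j\,[\,j+t_j\sqrt{-1}\,] : t\in[-\rho,\rho]^n\Big\},&
\beta&=\Big\{\sum_j\,[\,t_j+j\sqrt{-1}\,] : t\in\R^n\Big\}
\end{align*}
of $\Conf_n$, oriented by the coordinates $t_j$. The first is a cube. The second is a
submanifold of real codimension $n$ which is closed in $\Sym_n$. We have
\begin{equation}\label{eq:signs}
\Re p\geq-M\ \text{ on }\beta,\qquad \Re p<-M\ \text{ on }\partial\alpha .
\end{equation}
Both sets are contractible and contain $D_{\id}=\sum_j[\,j+j\sqrt{-1}\,]$. For $x\in X^n_1$,
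let $\alpha_x$ and $\beta_x$ be their lifts to $\Hur_n$ through the point $x$ over $D_{\id}$.

\begin{lema}\label{lem:pairing}
If the intersection number $\alpha_y\cdot\beta_x$ is zero for all $x,y\in X^n_1$, then
$\toba^n(X)_1=0$.
\end{lema}

\pf
The sets $\alpha$ and $\beta$ meet transversally at the divisors
$D_\pi=\sum_j[\,\pi(j)+j\sqrt{-1}\,]$, $\pi\in\Sim_n$. Up to a common factor $\pm1$, the sign
of the intersection at $D_\pi$ is $\sgn(\pi)$. The real parts are constant along $\alpha$, so
$\alpha_y$ passes through the tuple $y$ over every $D_\pi$.

Go from $D_{\id}$ to $D_\pi$ inside $\beta$, along a small generic perturbation of the segment.
Two points exchange the order of their real parts at most once, and when they do, the higher one
moves from right to left. So the resulting braid is the lift of a reduced word, and all its
crossings have the same sign. It follows that the matrix $(\alpha_y\cdot\beta_x)$ is, up to a
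sign, either $\sum_\pi\sgn(\pi)T_\pi$ or $\sum_\pi\sgn(\pi)T_\pi^{-1}$, restricted to $X_1^n$.
The first matrix is $\mathfrak S_n$ and the second is its transpose.
\epf

\section{Preliminaries on prehomogeneous vector spaces}\label{sec:pv}

From now on $\Gamma$, $U$, $O$, $u_0$, $H$, $A$, $f_i$ and $f$ are as in the Introduction, and
$N=\deg f$.

\subsection{Meridians}\label{subsec:meridians}
Let $O'$ be a non-empty Zariski open subset of an affine space. A \emph{meridian} of $O'$ is the
boundary of a small disc which is transversal to a hypersurface in the complement at a general
point. The meridians of one irreducible hypersurface form a conjugacy class of $\pi_1(O')$, and all
the meridians together generate this group.

The covering $\Gamma/H^\circ\to\Gamma/H=O$ gives an exact sequence
\begin{equation}\label{eq:pi1}
\pi_1(\Gamma)\to\pi_1(O)\to A\to1
\end{equation}
in which the first map has central image. Let $X_i\subseteq A$ be the image of the meridians of
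$\{f_i=0\}$. These classes generate $A$, so Section \ref{sec:racks} applies. If $I$ is empty, then
$A=1$ and there is nothing to prove.

The complement of $O$ in $\Omega=\{f\neq0\}$ has codimension at least $2$. Hence
$\pi_1(O)=\pi_1(\Omega)$, and $\Gamma/H^\circ$ extends to a $\Gamma$-equivariant $A$-covering
$\widetilde\Omega\to\Omega$. By \eqref{eq:pi1}, $\overline A=\overline{\pi_1(\Omega)}$ depends
only on the polynomial $f$.

\subsection{The dual invariant}
The polynomial $f$ is homogeneous and there is a character $\chi$ of $\Gamma$ with
$f(\gamma u)=\chi(\gamma)f(u)$. Let
\[
\lambda=df(u_0)/f(u_0)\in U^*.
\]
The following fact is standard, see \cite[Chapter 2]{K2}. We include the proof since we do not
assume that $U$ is regular.

\begin{lema}\label{lem:dual}
There is a homogeneous polynomial $f^*$ of degree $N$ on $U^*$ such that
$f^*(\gamma\xi)=\chi(\gamma)^{-1}f^*(\xi)$ and $f^*(\lambda)\neq0$.
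\end{lema}

\pf
Choose coordinates on $U$ in which a maximal compact subgroup of $\Gamma$ acts by unitary matrices.
Let $f^*$ be obtained from $f$ by conjugating the coefficients. The transformation rule holds on the
compact subgroup, hence on $\Gamma$. The rational function $f^*(df)/f^{N-1}$ on $U$ is
$\Gamma$-invariant, so it is constant. Let $u$ be a point of the unit sphere where $|f|$ is maximal.
Then $df(u)=Nf(u)\,\bar u$, so $f^*(df(u))=(Nf(u))^N\,\overline{f(u)}\neq0$.
Thus the constant is not zero.
\epf

\subsection{Irreducible spaces}
We record what we need from the classification of Sato and Kimura.

\begin{lema}\label{lem:irreducible}
If $U$ is irreducible, then $\overline A\in\Sc$.
\end{lema}

\pf
We may assume that $I\neq\emptyset$. Castling transformations preserve the generic isotropy
group, and $\overline A$ depends only on the image of $\Gamma$ in $\GL(U)$. By \cite[\S7]{SK} we may
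then assume that $U$ is one of the $29$ types of reduced regular spaces, or else the space of
$2m\times3$ matrices under $\GL_1\times\Sp_{2m}\times\SO_3$, $m\geq2$.

In the last case, the Gram matrix of the columns maps $O$ onto the complement of a quadratic cone
in $\Lambda^2\C^3$. The fibers are orbits of $\Sp_{2m}$ with connected isotropy groups, so they are
simply connected. Therefore $\pi_1(O)\simeq\Z$.

Each of the regular spaces is of parabolic type, or arises from one of parabolic type by
restriction to a subgroup with the same invariant $f$; see \cite{R}. (The restrictions are the
square matrices and the entries with a factor $\Spin_7$, $\Spin_9$, $\Spin_{11}$ or $\mathbf G_2$.)
By Subsection \ref{subsec:meridians} it is enough to consider the parabolic type. Here
$U=\mathfrak g_1$ for a $\Z$-graded simple Lie algebra $\mathfrak g$, and $\Gamma$ is the connected
subgroup of the adjoint group with Lie algebra $\mathfrak g_0$. By regularity, $u_0$ belongs to an
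$\mathfrak{sl}_2$-triple whose semisimple element is twice the grading element. So $H$ is the
centralizer of this triple, and $A$ is the component group of the centralizer of the nilpotent
element $u_0$. This group is an elementary abelian $2$-group, $\Sim_3$, $\Sim_4$ or $\Sim_5$
\cite{Al}, \cite[Chapters 6 and 8]{CM}.
\epf

\subsection{Reduction to the irreducible case}\label{subsec:reduction}
The next lemma will handle the blocks with one element. For the sake of the induction, we allow
affine actions of groups that are not reductive.

\begin{lema}\label{lem:one-class}
Let a connected linear algebraic group $\Lambda$ act by affine transformations on an affine space
$F$, with an open orbit $O_F$. Let $Q$ be a finite group generated by a conjugacy class $Y$.
If there is a surjection $\varphi\colon\pi_1(O_F)\to Q$ that sends every meridian into
$Y\cup\{1\}$, then $\overline Q\in\Sc$.
\end{lema}

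\pf
We argue by induction on $\dim F$, the case of a point being clear. Let $F'$ be the quotient of
$F$ by a maximal proper $\Lambda$-stable space of translations, and let $O'\subseteq F'$ be the
image of $O_F$. Fix $u'\in O'$, let $F''$ be the fiber of $F\to F'$ over $u'$ and set
$O''=O_F\cap F''$. The set $O''$ is an orbit of the stabilizer $\Lambda_{u'}$. It is open in $F''$,
hence connected, so it is also an orbit of $\Lambda_{u'}^\circ$.

By homogeneity the pair $(F,O_F)$ is locally trivial over $O'$, with fiber $(F'',O'')$.
Thus the meridians of $O''$ are meridians of $O_F$, and the sequence
\[
\pi_1(O'')\to\pi_1(O_F)\to\pi_1(O')\to1
\]
is exact. If some meridian of $O''$ is sent into $Y$, then the image of $\pi_1(O'')$ is a normal
subgroup of $Q$ that meets $Y$. So it is $Q$, and we apply the inductive hypothesis to $F''$.

Otherwise $\varphi$ factors through $\pi_1(O')$. The linear part of the action on $F'$ is
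irreducible, so the unipotent radical of $\Lambda$ acts on $F'$ by translations. These form a
$\Lambda$-stable subspace. If this subspace is not zero, then $O'=F'$ and $Q=1$. If it is zero, then
$\Lambda$ acts through a reductive group and has a fixed point. In that case $F'$ is an irreducible
reductive prehomogeneous vector space. By Lemma \ref{lem:irreducible} and \eqref{eq:pi1},
$\overline Q$ is a centerless quotient of a member of $\Sc$.
\epf

\section{The Nichols algebra of the rack of meridians}\label{sec:vanishing}

Fix $n>N$. Our aim is to prove that the intersection numbers in Lemma \ref{lem:pairing} vanish.
We shall compute them in a manifold $\Zc$ of sections of the bundles $U_E$ on $\Pb^1$. This manifold
also contains the sections for which branch points collide, and the relevant
homology group of $\Zc$ is zero.

\subsection{A space of sections}
Fix a faithful $\Gamma$-module $W$ and integers $m\geq0$ and $k>\max\{2m,2\}$. The value of $m$ will
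be chosen in Lemma \ref{lem:lift}. For a principal $\Gamma$-bundle $E$ on $\Pb^1$, let $L_E$ be the
line bundle associated with $\chi$. Let $\Bc$ be the moduli stack of pairs $(E,\tau)$ such that
\begin{itemize}[leftmargin=*]
\item $\deg L_E=n$, and $W_E$ is a sum of line bundles of degrees in $[-m,m]$;
\item $\tau$ is a trivialization of $E$ over the divisor $k\infty$, that is, modulo $w^k$.
\end{itemize}
Let $\Zc$ be the moduli stack of triples $(E,\tau,s)$, where $(E,\tau)\in\Bc$ and
$s\in H^0(\Pb^1,U_E)$ satisfies $s(\infty)=u_0$ in the trivialization $\tau$.
The section $f(s)$ of $L_E$ does not vanish at $\infty$. Its divisor defines a morphism
\[
\delta\colon\Zc\to\Sym_n .
\]

\begin{lema}\label{lem:smooth}
$\Bc$ and $\Zc$ are separated algebraic spaces of finite type, and $\Zc$ is smooth.
\end{lema}

\pf
The bundles $E$ as above form an algebraic stack of finite type, see \cite{Wa}, and hence so does
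$\Bc$. As $k>2m$, a homomorphism $W_E\to W_{E'}$ that vanishes on $k\infty$ is zero. So the objects
of $\Bc$ have no automorphisms. Moreover, for two families of objects, the spaces
$H^1(\mathcal Hom(W_E,W_{E'})(-k\infty))$ form a vector bundle on the base. The obstruction to
extend the map given by the trivializations to a homomorphism $W_E\to W_{E'}$ is a section of this
bundle, and the extension is unique. The same holds in the opposite direction, and to respect the
$\Gamma$-structures is a closed condition. Thus the locus where the two families are isomorphic is
closed, and $\Bc$ is a separated algebraic space. The morphism $\Zc\to\Bc$ is affine and of finite
type.

The deformations of $(E,\tau,s)$ are controlled by the complex
\[
(\operatorname{Lie}\Gamma)_E(-k\infty)\longrightarrow U_E(-\infty),\qquad \xi\mapsto\xi\cdot s,
\]
placed in degrees $0$ and $1$. The obstructions lie in its second hypercohomology group, which is
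$H^1$ of the cokernel. The section $s$ takes values in the open orbit outside a finite set.
So the cokernel is a torsion sheaf and there are no obstructions.
\epf

We regard $\Zc$ as a complex manifold, and we set
\[
\Zc^+=\{\Re p\geq-M\},\qquad \Zc^-=\{\Re p<-M\}.
\]

\subsection{A vanishing theorem}
This is the only place in the section where the inequality $n>N$ is used.

\begin{lema}\label{lem:acyclic}
$H_*(\Zc,\Zc^-)=0$.
\end{lema}

\pf
Write $s=u_0+u_1w+u_2w^2+\cdots$ in the trivialization $\tau$, and consider the map
\[
q\colon\Zc\to\Bc\times U,\qquad (E,\tau,s)\mapsto(E,\tau,u_1).
\]
A non-empty fiber of $q$ is an affine space over $H^0(U_E(-2\infty))$. For $\sigma$ in this vector
space, let $v(\sigma)\in U$ be the coefficient of $w^2$ in $\sigma$.

We first compute $p$ on a fiber. Let $e$ be the section of $L_E$ with divisor $n[0]$ and value $1$
at $\infty$. If $\delta(E,\tau,s)=z_1+\dots+z_n$, then
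$f(s)=f(u_0)\prod_j(1-z_jw)\,e$. Hence, in the trivialization $\tau$,
\[
\log\frac{f(s)}{f(u_0)}\equiv\log e-\Big(\sum_j z_j\Big)w-\frac p2\,w^2 \pmod{w^3}.
\]
The series $e$ depends only on $(E,\tau)$. Replacing $s$ by $s+\sigma$ adds
$\lambda(v(\sigma))\,w^2$ to the left side. Therefore
\begin{equation}\label{eq:linear}
p(E,\tau,s+\sigma)=p(E,\tau,s)-2\lambda(v(\sigma)).
\end{equation}

We claim that $\lambda\circ v\neq0$. Suppose the contrary. By the exact sequence
\[
H^0(U_E(-2\infty))\overset{v}{\longrightarrow}U\longrightarrow H^1(U_E(-3\infty)),
\]
$\lambda$ is then the pullback of a linear form on $H^1(U_E(-3\infty))$. Serre duality identifies
this form with a section $\eta$ of
\[
U_E^*\otimes\omega_{\Pb^1}(3\infty)\simeq U_E^*\otimes\Oc(1)
\]
whose value at $\infty$ is a non-zero multiple of $\lambda$. By Lemma \ref{lem:dual}, $f^*(\eta)$ is a
section of $L_E^{-1}\otimes\Oc(N)$ that does not vanish at $\infty$. But this line bundle has
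degree $N-n<0$. The claim follows.

By the claim and \eqref{eq:linear}, every non-empty fiber of $q|_{\Zc^+}$ is a closed half-space in
a real affine space. Its cohomology with compact supports is zero. Base change and the Leray
spectral sequence give $H_c^*(\Zc^+)=0$. Finally, $\Zc^+$ is closed in the oriented manifold
$\Zc$, so $H_*(\Zc,\Zc^-)=0$ by Poincar\'e--Alexander duality on each connected component.
\epf

\subsection{From sections to coverings}
Let $\Zc^\circ=\delta^{-1}(\Conf_n)$. Take $(E,\tau,s)\in\Zc^\circ$, with divisor $D$.
Over $\Pb^1-D$, the section $s$ is a $\Gamma$-equivariant map from $E$ to $\Omega$. The pullback of
$\widetilde\Omega$ descends to an $A$-covering of $\Pb^1-D$. The trivialization $\tau$ and the
point $H^\circ\in\Gamma/H^\circ$ provide a point of this covering over $\infty$.

Each point of $D$ is a simple zero of $f(s)$, hence a simple zero of exactly one $f_i(s)$.
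We give it the label $i$. At that point $s$ crosses $\{f=0\}$ transversally at a smooth point, so
the local monodromy lies in $X_i$. We obtain a continuous map
\[
h\colon\Zc^\circ\to\Hur_n
\]
over $\Conf_n$.

\begin{lema}\label{lem:lift}
Let $y\in X_1^n$. If $m$ is large enough, then there is a continuous map
$\widetilde\alpha\colon\alpha_y\to\Zc^\circ$ such that $h\circ\widetilde\alpha=\id$.
\end{lema}

\pf
Lift $y_1,\dots,y_n$ to elements $g_1,\dots,g_n\in H$ with $g_1\cdots g_n=1$. This is possible
because $y_1\cdots y_n=1$. Put $z_j(t)=j+t_j\sqrt{-1}$ and $D_t=\sum_j[z_j(t)]$, for $t$ in a thin
complex neighborhood of $[-\rho,\rho]^n$. Let $P_t$ be the flat principal $H$-bundle on
$\Pb^1-D_t$, trivialized at $\infty$, with monodromy $(g_1,\dots,g_n)$. These bundles form an
isomonodromic family. The $\Gamma$-bundle $E_t=P_t\times^H\Gamma$ comes with the section $s_t$ of
$U_{E_t}$ defined by the $H$-fixed vector $u_0$. We extend $(E_t,s_t)$ over the points $z_j(t)$.

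Let $\Delta$ be the disc of radius $1/3$ and $\Delta^*=\Delta-\{0\}$. If $y_j\in X_i$, choose a
holomorphic map $\gamma_j\colon\Delta\to U$ with $\gamma_j(\Delta^*)\subseteq O$, which is
transversal to $\{f_i=0\}$ at a general point $\gamma_j(0)$. The pullback of $\Gamma\to O$ by
$\gamma_j$ is a principal $H$-bundle on $\Delta^*$. So is the restriction of $P_0$ to
$z_j(0)+\Delta^*$.

Topological $H$-bundles on $\Delta^*$ are classified by the conjugacy classes of $A$, and both of
ours have class $X_i$. Since $\Delta^*$ is Stein, they are holomorphically isomorphic by Grauert's
theorem \cite{G}. Fix an isomorphism, and carry it to $z_j(t)+\Delta^*$ by translation and
parallel transport. It identifies $(E_t,s_t)$ on this punctured disc with the trivial
$\Gamma$-bundle endowed with the section $\gamma_j$. The $n$ discs are disjoint, so we can glue in
these trivial bundles over the whole discs.

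The result is a holomorphic family of pairs $(E_t,s_t)$ on $\Pb^1$. The section $f(s_t)$ has
divisor $D_t$, hence $\deg L_{E_t}=n$. The flat structure trivializes $E_t$ near $\infty$, and there
$s_t=u_0$. By semicontinuity the splitting types of $W_{E_t}$ are bounded on the compact cube.
So for $m$ large we get, by GAGA, a holomorphic map from a neighborhood of the cube to $\Zc^\circ$.
The covering attached to $(E_t,s_t)$ is $P_t/H^\circ$, which has monodromy $y$.
\epf

\subsection{The components of trivial degree}
We can now finish the computation.

\begin{prop}\label{prop:vanishing}
If $n>\deg f$, then $\toba^n(X)_1=0$.
\end{prop}

\pf
Let $x,y\in X_1^n$ and choose $m$ as in Lemma \ref{lem:lift}. Set
$\widetilde\beta=h^{-1}(\beta_x)$. Since $\beta$ is closed in $\Sym_n$ and contained in $\Conf_n$,
the set $\widetilde\beta$ is closed in $\Zc$ and contained in $\Zc^\circ$. By \eqref{eq:signs} it is
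disjoint from $\Zc^-$. Let $\vartheta\in H^n(\Zc,\Zc^-)$ be the image of the Thom class of
$\beta_x$ under
\begin{multline*}
H^n(\Hur_n,\Hur_n-\beta_x)\overset{h^*}{\longrightarrow}
H^n(\Zc^\circ,\Zc^\circ-\widetilde\beta)\\
\simeq H^n(\Zc,\Zc-\widetilde\beta)\longrightarrow H^n(\Zc,\Zc^-),
\end{multline*}
where the isomorphism is excision.

By \eqref{eq:signs} again, $\widetilde\alpha$ sends the boundary of $\alpha_y$ into $\Zc^-$. So it
defines a class $[\widetilde\alpha]\in H_n(\Zc,\Zc^-)$. As $h\circ\widetilde\alpha=\id$, we have
\[
\alpha_y\cdot\beta_x=\pm\langle\vartheta,[\widetilde\alpha]\rangle .
\]
The right side is zero by Lemma \ref{lem:acyclic}. We conclude by Lemma \ref{lem:pairing}.
\epf

\section{Generic isotropy groups}\label{sec:isotropy}

It remains to put together the two kinds of blocks.

\begin{prop}\label{prop:structure}
Let $X$ be the rack of meridians of a reductive prehomogeneous vector space. Then $A$ is the
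product of the pairwise commuting normal subgroups $A_J$, where $J$ runs over the blocks of $X$, and
each $A_J$ is as in Table \ref{tab:blocks}.
\end{prop}

\pf
The first assertion was noted before Proposition \ref{prop:blocks}. By Theorem \ref{thm:nichols}
we have $\dim\toba(X)<\infty$. So Proposition \ref{prop:blocks} settles the blocks with at least two
elements.

Let $J=\{i\}$, let $K$ be the product of the $A_{J'}$ with $J'\neq J$, and set $Q=A/K$. The image
$Y$ of $X_i$ is a conjugacy class that generates $Q$. The surjection $\pi_1(O)\to Q$ sends the
meridians of $\{f_i=0\}$ into $Y$ and kills all the others. By Lemma \ref{lem:one-class},
$\overline Q\in\Sc$. Now $Q\simeq A_J/(A_J\cap K)$, and $A_J\cap K$ is central in $A_J$. Therefore
$\overline{A_J}\simeq\overline Q\in\Sc$.

If $\overline{A_J}=1$, then $A_J$ is nilpotent. It is generated by one of its conjugacy classes, so
its abelianization is cyclic. Hence $A_J$ is cyclic.
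\epf

\begin{obs}
By \eqref{eq:pi1}, the first assertion of Theorem \ref{thm:main} holds for $\pi_1(O)$ as well. That
is, modulo its hypercenter, the fundamental group of the open orbit of a reductive prehomogeneous
vector space is a direct product of copies of $\Sim_3$, $\Sim_4$ and $\Sim_5$.
\end{obs}

\begin{obs}
Corollary \ref{cor:quotients} concerns the group attached to the whole open orbit. Extensions with a
smaller Galois group still appear among the rational orbits, on thin subsets of $O$. For instance,
quartic fields with group $\Alt_4$ come from pairs of ternary quadratic forms whose discriminant is a
square. The corollary says that no reductive prehomogeneous vector space, reducible or not, has such
extensions as its generic ones over $\C$.
\end{obs}

\end{document}
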